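\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rmk}[tm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Zeta functions of varieties fibred over curves]
{Quantum computation of zeta functions\\ of varieties fibred over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a variety over $\F_q$ that is fibred over a plane curve, with equations of degree $d$ along the base and with fibres of bounded degree in a space of bounded dimension. Its zeta function is computed by a quantum algorithm in time polynomial in $d$ and $\log q$, by using exact Chebotarev counts and deformations of tame covers. In particular, $L$-functions of elliptic curves over global function fields can be computed in quantum polynomial time.
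\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field with $q$ elements and characteristic $p$, let $C=\{h(t,u)=0\}$ be a plane curve of degree at most $d$, and let
\begin{equation}\label{X}
X=\{h=f_1=\cdots=f_m=0\}\subseteq C\times\A^n,
\qquad f_i\in k[t,u,x_1,\ldots,x_n].
\end{equation}
Here $f_i$ has degree at most $d$ in $(t,u)$ and at most $e$ in $x=(x_1,\ldots,x_n)$. We fix $n,m,e$, and we let $d$ and $q$ grow. The Betti numbers of $X$ are unbounded, but both the equations and the zeta function $Z(X,T)$ have length polynomial in $d\log q$. The problem is to compute the latter from the former in polynomial time.

For $n=0$, Kedlaya \cite{Ke} solved this problem on a quantum computer, and he asked about higher dimensions \cite[\S10]{Ke}. The $p$-adic methods \cite{LW,Ha} work in every dimension, but on a single input they take time exponential in $\log p$. The $\ell$-adic methods of Schoof and Pila \cite{Sc,Pi}, and their extension to a fixed surface by Saxena and Venkatesh \cite{SV}, are polynomial in $\log q$ when the degree is fixed. Roy, Saxena and Venkatesh \cite{RSV} let both parameters grow, and give a quantum algorithm for the factor of the zeta function that comes from $H^1$. We know of no earlier algorithm, classical or quantum, that computes the whole zeta function in polynomial time, even for the elliptic surfaces $y^2=x^3+a(t)x+b(t)$.

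Our main result, Theorem \ref{main}, is that {\em for all fixed $n,m,e$, a quantum algorithm computes $Z(X,T)$ in time polynomial in $d$ and $\log q$}. There is no assumption on $p$ or on the singularities of $X$, and no unproved hypothesis is used. Consequences are derived in \S\ref{appl}. The theorem does not cover all varieties of a fixed dimension: a general surface of growing degree in $\PP^3$ remains out of reach; see Remark \ref{limit}.

The elliptic surface above shows the first half of the argument. Let $\ell$ be a small prime. The number of points of the fibre over $t\in k$ is determined modulo $\ell$ by the Frobenius class of $t$ in the $\ell$-division cover of the line. There are too many values of $t$ to visit, but there are fewer than $\ell^4$ classes. The number of $t$ in a given class is obtained by counting points on twists of the cover. These twists are curves of genus polynomial in $d\ell$, so that Kedlaya's algorithm applies; see Proposition \ref{cheb}. The Chinese remainder theorem concludes, as in \cite{Sc}.

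For fibres of higher dimension there are no division polynomials, and the second half of the argument supplies a substitute. We cut $X$ into finite covers of towers of punctured lines, and we compute direct images of sheaves one variable at a time (Theorem \ref{push}). The first cohomology of a sheaf on a punctured line is computed by a cover of degree polynomial in $\ell$. We find this cover on one closed fibre by means of class groups, deform it formally, and recover it on the generic fibre from a Taylor expansion. The precision required is polynomial, because of a positivity property of families of stable curves; see Proposition \ref{degree}.

Several ingredients have a history. The towers are a form of Artin's good neighbourhoods \cite[XI]{SGA4}, which Madore and Orgogozo \cite{MO} used to prove that \'etale cohomology is computable. Lauder \cite{La} used fibrations recursively in the $p$-adic setting. Levrat \cite{Lev} computes cohomology on curves as the cohomology of the group of a suitable cover. Approximating a small piece of the torsion of a large Jacobian, and recognizing it by a height bound, is the strategy of Couveignes and Edixhoven \cite{CE}; Mascot \cite{Ma} obtains the approximations by Hensel lifting. Twisting is the classical device in the proof of Chebotarev's theorem for function fields.

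\section{Notation and background results}

The letter $\ell$ denotes a prime different from $p$. A {\em sheaf} is a lisse \'etale sheaf of finite-dimensional $\F_\ell$-vector spaces. For a sheaf $\cL$ on a $k$-variety $B$, we set
\[
S(\cL):=\sum_{b\in B(k)}\Tr(\mathrm{Frob}_b\mid\cL_{\bar b})\in\F_\ell,
\]
where $\mathrm{Frob}_b$ is the geometric Frobenius.

Polynomials are stored densely, and the number of variables is always bounded. In particular, linear algebra over rational function fields takes polynomial time. A finite separable field extension is given by the minimal polynomial of a primitive element. Algorithms may use randomness. The error probability of each subroutine can be made exponentially small at polynomial cost, and we make polynomially many calls, so we do not keep track of it.

\begin{tm}\label{small}
{\rm({\bf Small characteristic and degree bounds})}
Fix $\nu$ and $m$. Let $Y\subseteq\A^\nu_k$ be defined by $m$ polynomials of degree at most $d$.
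\begin{enumerate}
\item $Z(Y,T)$ can be computed in time polynomial in $p$, $d$ and $\log q$.
\item The numerator and the denominator of $Z(Y,T)$ have degree at most $\beta:=(4d+9)^{\nu+m}$. Hence $Z(Y,T)$ is recovered by linear algebra from the numbers $\#Y(\F_{q^i})$, $i\le2\beta$.
\end{enumerate}
\end{tm}
\begin{proof}
See \cite{LW} for (1) and \cite{Bo} for (2).
\end{proof}

\begin{tm}\label{curves}
{\rm({\bf Computations on curves})}
Let $Y$ be a smooth projective geometrically connected curve over a finite field $k'$, given by a possibly singular plane model.
\begin{enumerate}
\item Places above a given point, local expansions, divisors of functions, Riemann--Roch spaces and reduced representatives of divisor classes can be computed in time polynomial in $\log\#k'$, the degree of the model, and the degrees and precisions involved.
\item A quantum algorithm computes $\#Y(k')$, a decomposition of $\Pic^0(Y)$ into cyclic groups with explicit generators, and the coordinates of a given class, in time polynomial in the same quantities.
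\end{enumerate}
\end{tm}
\begin{proof}
For (1), see \cite{He,Di}. For (2), see \cite{Ke,EH}, together with the quantum algorithm for finite abelian groups \cite{CM}.
\end{proof}

\begin{pr}\label{galois}
{\rm({\bf Splitting fields})}
Let $F$ be a finite separable extension of $k(y_1,\ldots,y_\nu)$, with $\nu$ fixed. Let $P\in F[z]$ have a separable splitting field of degree at most $\beta$. Assume that $p$ exceeds a suitable polynomial in $\beta$ and the degrees in the input. Then the splitting field, its automorphisms, and the fixed field of any given subgroup can be computed in time polynomial in $\beta$ and the length of the input.
\end{pr}
\begin{proof}
This is the argument of \cite{Lan}. Factoring over a finite separable extension of $k(y)$ reduces, by taking norms \cite{Tr}, to factoring over $k$ in boundedly many variables \cite{Le}. Rescale so that the generator of $F$ and the roots of $P$ are integral over $k[y]$. Adjoin the roots one at a time. At each step, take as primitive element a $k$-linear combination of the generator and of the roots adjoined so far, and factor $P$ afresh. The pole order of such a combination along the hyperplane at infinity is bounded independently of the number of terms. Its minimal polynomial therefore has polynomially bounded degree, uniformly in the step. Automorphisms are found by factoring, and fixed fields by linear algebra.
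\end{proof}

\begin{tm}\label{tame}
{\rm({\bf Tame covers in families})}
Let $B$ be a smooth connected $k$-variety, and let $D\in\cO(B)[x]$ be monic of degree $s\ge1$, with invertible discriminant. Let $\pi:U=\{D\ne0\}\to B$ be the projection.
\begin{enumerate}
\item If a sheaf $\cL$ on $U$ has monodromy of order prime to $p$, then the $R^i\pi_!\cL$ are lisse, and
\begin{equation}\label{trace}
S(\cL)=S(R^2\pi_!\cL)-S(R^1\pi_!\cL).
\end{equation}
\item Assume that $D(0)$ is invertible. The finite \'etale covers of $U$ whose monodromy on the geometric fibres has order prime to $p$ are classified by a quotient $\Pi\rtimes\pi_1(B)$ of $\pi_1(U)$, split by the section $x=0$. The group $\Pi$ is the prime-to-$p$ fundamental group of every geometric fibre, and it is topologically generated by $s$ elements.
\item For such a cover $T$, the normalization $\overline T$ of $\PP^1_B$ in $T$ is smooth and proper over $B$. \'Etale locally along the boundary, it is obtained by extracting a root of a local equation of the boundary, of order prime to $p$.
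\end{enumerate}
\end{tm}
\begin{proof}
For (1), see \cite[2.1.2]{Lau} and the trace formula in \cite[Rapport]{SGA45}. For (2) and (3), see \cite[XIII, 2.12, 4.3, 4.4 and 5.5]{SGA1}.
\end{proof}

\section{Zeta functions via direct images}

The main results are proved in \S\ref{results}. We set up the language in \S\ref{towers} and prove the preparatory results in \S\ref{prep}.

\subsection{Towers and presentations}\label{towers}

\subsubsection{Towers and cells}

\begin{defi}
A {\em tower} of height $j\ge0$ over a scheme $B_0$ is a sequence $B_j\to\cdots\to B_0$ with
\[
B_i=\{D_i\ne0\}\subseteq B_{i-1}\times\A^1,
\]
where $D_i\in\cO(B_{i-1})[x_i]$ is monic, of positive degree, and has invertible discriminant. A {\em cell} of height $j$ is a scheme $\{P=0\}\subseteq B_j\times\A^1$, where $P\in\cO(B_j)[z]$ is monic with invertible discriminant. It is finite \'etale over $B_j$.
\end{defi}

Let $M$ be the affine space over $\Z$ of $m$-tuples of polynomials of degree at most $e$ in $n$ variables. Let $\mathcal X\subseteq\A^n_M$ be the universal zero locus.

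\begin{lm}\label{cells}
There are an integer $N_0\geq 1$ and a finite partition of $M[1/N_0]$ into locally closed affine subschemes $M_\alpha$, such that each $\mathcal X_{M_\alpha}$ has a finite partition into locally closed subschemes that are isomorphic over $M_\alpha$ to cells of height at most $n$.
\end{lm}
\begin{proof}
Work first over a field $F$ of characteristic zero. Every nonempty open set $\{g\ne0\}\subseteq\A^j$ contains a tower. Indeed, let $D_j$ be the monic squarefree part of $x_jg$ over $F(x_1,\ldots,x_{j-1})$. Over a dense open subset of $\A^{j-1}$, it has regular coefficients and invertible discriminant, and it vanishes wherever $g$ does. Now use induction on $j$.

By the primitive element theorem, every integral $F$-variety thus has a dense open subset that is a cell. By noetherian induction, every $F$-variety has a finite partition into cells.

Apply this over the generic point of an integral closed subscheme of $M$ that dominates $\Spec\Z$, spread out, and use noetherian induction on $M$. What is left over lies above finitely many primes.
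\end{proof}

These data depend only on $n,m,e$. We choose them once, and they are part of the algorithm.

\subsubsection{Presentations of sheaves}
Until the proof of Theorem \ref{main}, the curve $C$ is geometrically irreducible, $p>d$, and $h$ is monic in $u$, with degree in $u$ equal to its total degree. Let $B_0\subseteq C$ be a nonempty open set on which $h_u:=\partial h/\partial u$ does not vanish, and let $B_\bullet$ be a tower over it. Set $K:=k(C)$ and $F_j:=K(x_1,\ldots,x_j)$.

A list of elements of $F_j$ has {\em size} at most $\sigma$ if it is written over a common denominator by using polynomials in $t,u,x_1,\ldots,x_j$ of total degree at most $\sigma$.

\begin{defi}
A {\em presentation} of a sheaf $\cL$ on $B_j$ consists of a finite Galois extension $E=F_j[z]/(P)$, the list of the elements of $G=\Gal(E/F_j)$, and a faithful matrix representation $\rho$ of $G$ that is isomorphic to the generic stalk of $\cL$.
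\end{defi}

If $\cL$ has rank $r$, then $|G|\le\ell^{r^2}$.

In \S\ref{prep} and in Theorem \ref{push}, the height $j$, the rank $r$ and the degrees $\deg_{x_i}D_i$ are bounded. The equations of $B_0$, of the tower and of the presentation have size at most $\sigma$. The word {\em polynomial} means bounded by a fixed power of $\sigma d\ell\log_2q$. We assume that {\em $p$ is large}, by which we mean that it exceeds a sufficiently high fixed power of the same quantity. All the Galois groups below then have order less than $p$. Moreover, a nonzero polynomial of polynomial degree is nonzero at most points with coordinates in $k$.

\subsection{Preparatory results}\label{prep}

\subsubsection{Sums of traces on a curve}

\begin{pr}\label{cheb}
{\rm({\bf Exact Chebotarev counts})}
Given a presentation of a sheaf $\cL$ on $B_0$, the sum $S(\cL)$ can be computed in quantum polynomial time.
\end{pr}
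\begin{proof}
Let $R$ be the integral closure of $\cO(B_0)$ in $E$. Since $\rho$ is faithful, $\Spec R\to B_0$ is an \'etale $G$-torsor. For $g\in G$, let $n_g$ be the number of $k$-algebra maps $c:R\to\bar k$ such that
\begin{equation}\label{frob}
c(ga)=c(a)^q\qquad\text{for all }a\in R.
\end{equation}
These are the geometric points that lie over $B_0(k)$ and have arithmetic Frobenius element $g$. Each point of $B_0(k)$ has $|G|$ preimages. Hence the number of points of $B_0(k)$ with Frobenius in a conjugacy class $\mathcal C$ is the integer
\[
n_{\mathcal C}=\frac1{|G|}\sum_{g\in\mathcal C}n_g,
\qquad\text{and}\qquad
S(\cL)=\sum_{\mathcal C}n_{\mathcal C}\,\Tr\rho(\mathcal C^{-1}).
\]
We compute the $n_g$ as integers, so that it does not matter whether $\ell$ divides $|G|$.

Let $k_g/k$ be the extension whose degree is the order of $g$, and let $\varphi$ be its $q$-power automorphism. Set $R_g:=(R\otimes_kk_g)^{g\otimes\varphi}$. By Galois descent, $Y_g:=\Spec R_g$ is finite \'etale of degree $|G|$ over $B_0$, and its $k$-points are the maps $c$ satisfying \eqref{frob}. Thus $n_g=\#Y_g(k)$.

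The algebra $(E\otimes_kk_g)^{g\otimes\varphi}$ of rational functions on $Y_g$ is found by linear algebra, and it is split into fields by factoring. This gives plane models of polynomial degree for the components of $Y_g$. A component that is not geometrically connected has no $k$-point, because it is smooth. For each of the others, we count the points of the smooth projective model, and subtract the rational places that do not lie over $B_0$. Both steps are covered by Theorem \ref{curves}.
\end{proof}

\subsubsection{A cover that computes the cohomology of the fibres}
For the rest of \S\ref{prep}, let $j\ge1$, and let $\cL$ be a presented sheaf of rank $r$ on $B_j$. Write
\[
F:=F_{j-1},\qquad x:=x_j,\qquad D:=D_j,\qquad s:=\deg_xD.
\]
Translate $x$ by a constant so that $D(0)\ne0$ in $F$, and so that the polynomial $P$ of the presentation is regular and separable at $x=0$. Let $B\subseteq B_{j-1}$ be the open set where $D(0)\ne0$, and let $U\subseteq B_j$ be its preimage.

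By Theorem \ref{tame}, the dual of $\cL$ is a representation $L$ of $\Pi\rtimes\pi_1(B)$. Let $N\subseteq\Pi$ be the kernel of the action of $\Pi$. Set
\[
G_0:=\Pi/N,\qquad A:=\Hom_\Pi(N,L),\qquad
N':=\bigcap_{a\in A}\ker a,\qquad\Gamma:=\Pi/N',
\]
where homomorphisms are continuous and $\Pi$ acts on $N$ by conjugation. Put $\gamma:=|\Gamma|$.

\begin{lm}\label{group}
Let $a_0:=rs+r^5$.
\begin{enumerate}
\item We have $\dim A\le a_0$ and $\gamma\le\ell^{r^2+ra_0}$.
\item The subgroup $N'$ is stable under $\pi_1(B)$, which acts on $\Gamma$ through a group of order at most $\gamma^s$.
\item For $i=0,1$, we have $H^i(U_{\overline F},L)=H^i(\Gamma,L)$, compatibly with the Galois actions. These spaces have dimension at most $rs$.
\end{enumerate}
\end{lm}
\begin{proof}
An $L$-torsor on $U_{\overline F}$ has monodromy in $L\rtimes G_0$, which has order prime to $p$. Hence $H^i(U_{\overline F},L)=H^i(\Pi,L)$ for $i=0,1$. A cocycle on $\Pi$ is determined by its values on $s$ generators. Its restriction to $N$ lies in $A$, so that it factors through $\Gamma$. This gives the isomorphisms and the bound in (3).

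The inflation-restriction sequence
\[
H^1(\Pi,L)\longrightarrow A\longrightarrow H^2(G_0,L)
\]
is exact. The last term injects into $H^2(Q,L)$, where $Q$ is a Sylow $\ell$-subgroup of $G_0$. We have $|Q|=\ell^\mu$ with $\mu\le r^2$. The Hochschild--Serre spectral sequences for a central series of $Q$ give
\[
\dim H^2(Q,\F_\ell)\le\mu(\mu+1)/2\le r^4.
\]
The $Q$-module $L$ is an iterated extension of $r$ trivial modules. Hence $\dim A\le a_0$. Since $N/N'$ embeds in $L^{\dim A}$, we get (1).

Because $L$ is a representation of the whole semidirect product, the group $\pi_1(B)$ preserves $N$ and acts on $A$. It therefore preserves $N'$, and inflation is equivariant. Finally, an automorphism of $\Gamma$ is determined by the images of $s$ generators.
\end{proof}

Let $T\to U$ be the cover of degree $\gamma$ that corresponds to the subgroup $N'\rtimes\pi_1(B)$. It has a section $\xi:B\to T$ above $x=0$. Each geometric fibre $T_{\bar b}\to U_{\bar b}$ is the connected $\Gamma$-cover that the same construction attaches to $L|_{U_{\bar b}}$. Note that $(T,\xi)$ is defined over $B$ itself. This is the reason why the functions to be recognized below are rational, and not merely algebraic.

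\subsubsection{The cover on one closed fibre}
Choose a point $b$ of $B$, with values in an extension of $k$ of degree at most $d$, at which the presentation has good reduction. This means that its denominators and the discriminant of $P$ do not vanish identically on $U_b$. A random choice of the coordinates $t,x_1,\ldots,x_{j-1}$ in $k$ succeeds with high probability.

\begin{lm}\label{fibre}
In quantum polynomial time, one can compute a finite extension $k'$ of $k(b)$, and a cover of $U_b$ over $k'$ with a rational point above $x=0$, which is isomorphic to $(T_b,\xi)\otimes k'$.
\end{lm}
\begin{proof}
Reducing the presentation at $b$ gives a $G$-torsor over $U_b$. Over an extension $k_1$ of polynomial degree, we may assume that it has a geometrically connected component $Y^\circ$ with a rational point, and that $\mu_\ell\subseteq k_1$. Identify $\mu_\ell$ with $\F_\ell$, and the stabilizer of $Y^\circ$ with $G_0$. Then
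\[
A=\bigl(H^1(Y^\circ_{\bar k},\mu_\ell)\otimes L\bigr)^{G_0}.
\]

Let $k_i/k_1$ have degree $i$, and let $Y$ be the smooth completion of $Y^\circ_{k_i}$. By Kummer theory and the Hochschild--Serre spectral sequence, the subspace $H_i$ of $H^1(Y^\circ_{\bar k},\mu_\ell)$ fixed by the Frobenius of $k_i$ is
\[
H_i=\{f\in k_i(Y)^\times:\ \ell\mid\operatorname{ord}_yf\text{ for all }y\in Y^\circ\}\big/\,k_i^\times\,k_i(Y)^{\times\ell}.
\]
Take the orders of $f$ modulo $\ell$ at the places of $Y\setminus Y^\circ$. The kernel of this map on $H_i$ is $\Pic(Y)[\ell]$, via $f\mapsto\operatorname{div}(f)/\ell$. Its image consists of the tuples $(n_y)$ such that $\sum n_yy\in\ell\Pic(Y)$.

Theorem \ref{curves}(2) and linear algebra over $\Z$ give bases of the kernel and of the image. Each basis element is represented by a principal divisor $\sum n_yy-\ell Z$, with $0\le n_y<\ell$ and $Z$ reduced. This divisor has polynomially many zeros and poles, so that Theorem \ref{curves}(1) gives a function that defines it. The same computations express any given element of $H_i$ in the resulting basis. We thus obtain the action of $G_0$ on $H_i$, and the subspace $A_i:=(H_i\otimes L)^{G_0}$ of $A$.

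The Frobenius of $k_1$, acting on the first factor, commutes with $G_0$. It acts on $A$ with order at most $\ell^{a_0}$. Therefore $A_i=A$ for any $i\le\ell^{a_0}$ that maximizes $\dim A_i$. Fix such an $i$. Contracting $A$ with the dual of $L$ gives a subspace of $H_i$ of dimension at most $ra_0$. Adjoin to $k_i(Y)$ the $\ell$-th roots of a basis of this subspace. By the definition of $N'$, the resulting cover is geometrically isomorphic to $T_b$.

A further extension of degree at most $\gamma$ provides a rational point above $x=0$. The cover is geometrically Galois, so there is a unique geometric isomorphism with $T_b$ taking this point to $\xi$. Being unique, it is defined over the ground field.
\end{proof}

We enlarge $k'$ so that it contains the roots of $D(b,x)$.

\subsubsection{A distinguished basis and its degree}
Let $\Delta\subseteq\overline T$ be the inverse image of the divisor $\{D=0\}\subseteq\PP^1_B$. The divisor $3\Delta$ has degree $3s\gamma$ on the fibres, whose genus $g$ satisfies $2g-2\le(s-1)\gamma$. It is therefore nonspecial and very ample on each fibre. Consequently, the direct image $V$ of $\cO(3\Delta)$ on $B$ is locally free, of rank $w\le3s\gamma+1$, and its formation commutes with base change.

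The function $x$ is a local parameter along $\xi$. Write
\[
v=\sum_{\nu\ge0}c_\nu(v)\,x^\nu
\]
for the expansion of a section $v$ of $V$ along $\xi$. A nonzero element of the fibre $V_b$ has at most $3s\gamma$ zeros. We can thus compute a set $I\subseteq\{0,\ldots,3s\gamma\}$ such that the $c_i$, $i\in I$, form a basis of the dual of $V_b$. Near $b$, the bundle $V$ has a unique basis $(v_i)_{i\in I}$ with $c_{i'}(v_i)=\delta_{ii'}$ for $i,i'\in I$. All the coefficients $c_\nu(v_i)$ belong to $F$ and are regular at $b$.

Choose one of the $j$ factors of $C\times\A^{j-1}$. Then $F$ is the function field of a curve over the function field of the product of the other factors. The degrees of an element of $F$, as a function on these $j$ curves, are its {\em partial degrees}.

\begin{pr}\label{degree}
{\rm({\bf Degree bound})}
Let $J\ge3s\gamma$. For $\nu\le J$ and $i\in I$, the partial degrees of $c_\nu(v_i)$ are at most $wJ\sigma d$.
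\end{pr}
\begin{proof}
Choose a factor, and extend the constant field to its algebraic closure. Let $Y_0$ be the corresponding smooth complete curve. The coefficients of $D$ define a map from $Y_0$ to $\PP^s$ of degree at most $\sigma d$. We pass to a sufficiently large finite cover $Y\to Y_0$. Its degree $\delta$ will cancel at the end.

{\em Step 1: a vector bundle of nonnegative degree.}
We may assume that the roots $a_1,\ldots,a_s$ of $D$ are rational functions on $Y$. Let $\mathcal P\to Y$ be the stable model of $\PP^1$ marked at $0,\infty,a_1,\ldots,a_s$. Since $p\nmid\gamma$, we may also assume that $\overline T$ extends to an admissible cover $\mathcal T\to\mathcal P$, and that the preimages of the markings are sections \cite{ACV}. Let $\Sigma$ be the sum of these sections. Then $\varpi:\mathcal T\to Y$ is a stable pointed curve, and $\omega^{\log}_{\mathcal T}:=\omega_{\mathcal T/Y}(\Sigma)$ is the pull-back of $\omega^{\log}_{\mathcal P}$.

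Set $\mathcal E:=\varpi_*\bigl((\omega^{\log}_{\mathcal T})^{\otimes3}\bigr)$; the higher direct image vanishes. The map $v\mapsto v\,(dx/x)^3$ identifies the generic fibre of $V$ with that of $\mathcal E$. We have $\omega^{\log}_{\mathcal T}\cdot\Sigma=0$, so that the Riemann--Roch theorem gives
\[
\deg\mathcal E=\deg\varpi_*\omega_{\mathcal T/Y}+3(\omega^{\log}_{\mathcal T})^2
=\deg\varpi_*\omega_{\mathcal T/Y}+3\gamma\,(\omega^{\log}_{\mathcal P})^2 .
\]
Both terms are nonnegative in every characteristic. The first is the degree of the Hodge bundle of a semiabelian scheme \cite[V.2]{FC}. For the second, the log canonical bundle of a family of stable pointed curves of genus zero is nef on the total space \cite{KT}. Hence $\deg\mathcal E\ge0$.

{\em Step 2: the poles of $c_\nu$.}
Let $y\in Y$, and let $a$ be one of the $a_l$ with $\operatorname{ord}_ya$ maximal. In the coordinate $z=x/a$, the only marking that specializes to $z=0$ is $0$ itself. Hence $z$ is a relative coordinate on $\mathcal P$ along this marking, at $y$. The cover is \'etale along $\xi$, so the same holds on $\mathcal T$. There $dz/z=dx/x$ generates $\omega^{\log}_{\mathcal T}$.

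It follows that a local section $v\,(dx/x)^3$ of $\mathcal E$ has $v\in\widehat\cO_{Y,y}[[x/a]]$. In other words, $\operatorname{ord}_yc_\nu(v)\ge-\nu\operatorname{ord}_ya$.

Let $\Theta$ be the sum of the divisors of zeros of the $a_l$. We have shown that, for $\nu\le J$, the functional $c_\nu$ is a morphism $\mathcal E\to\cO_Y(J\Theta)$. By Gauss's lemma, $\deg\Theta=\sum\deg a_l$ is the degree of the map $Y\to\PP^s$ given by $D$. Thus $\deg\Theta\le\delta\sigma d$.

{\em Step 3: minors.}
The maximal minors of $(c_0,\ldots,c_J)$ are sections of $(\det\mathcal E)^{-1}(wJ\Theta)$. This line bundle has degree at most $wJ\delta\sigma d$. By Cramer's rule, $c_\nu(v_i)$ is, up to sign, a ratio of two such minors. Its degree on $Y$ is therefore at most $wJ\delta\sigma d$, and we divide by $\delta$.
\end{proof}

\subsubsection{Deformation of the cover}
Let $\mathfrak m$ be the maximal ideal of $B\otimes k'$ at $b$. It is generated by $t-t(b)$ and the $x_l-x_l(b)$, $l<j$.

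\begin{pr}\label{taylor}
{\rm({\bf Taylor expansions})}
Let $J$ and $\mu$ be polynomially bounded. From the output of Lemma \ref{fibre}, the elements $c_\nu(v_i)\bmod\mathfrak m^\mu$, for $\nu\le J$ and $i\in I$, can be computed in classical polynomial time.
\end{pr}
\begin{proof}
Set $\Lambda:=\cO_{B\otimes k',b}/\mathfrak m^\mu$. It is a $k'$-algebra of polynomial dimension, because $j$ is bounded. In this proof, all fibres at $b$ are taken over $k'$.

The polynomial $D-D(b,x)$ is nilpotent in $\Lambda[x]$, so that $U_\Lambda=U_b\otimes_{k'}\Lambda$. Finite \'etale covers and their sections lift uniquely across nilpotent thickenings. Hence
\[
(T_\Lambda,\xi)=(T_b,\xi)\otimes_{k'}\Lambda .
\]
Only the compactification is deformed. By base change, $V\otimes\Lambda$ is the submodule of $\cO(T_b)\otimes\Lambda$ defined by conditions at the boundary points, which we now describe.

Over $x=\infty$ the boundary does not move, and the condition is regularity on $\overline T_b\otimes\Lambda$.

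Let $y\in\overline T_b$ lie over a root $a$ of $D(b,x)$, with ramification index $\epsilon$. Choose a local parameter $\tau$ at $y$ with $\tau^\epsilon=c(x-a)$, where $c\in k'(y)^\times$. Let $\tilde a\in\Lambda$ be the root of $D$ that lifts $a$. Put $\Lambda_y:=k'(y)\otimes_{k'}\Lambda$ and
\[
\tilde\tau:=\tau\Bigl(1-\frac{\tilde a-a}{x-a}\Bigr)^{1/\epsilon}\in\Lambda_y((\tau)).
\]
The binomial series has at most $\mu$ terms, and $\tilde\tau$ is the unique lift of $\tau$ with $\tilde\tau^\epsilon=c(x-\tilde a)$. By Theorem \ref{tame}(3), the completed local ring of $\overline T_\Lambda$ at $y$ is $\Lambda_y[[\tilde\tau]]$. The condition at $y$ is therefore
\begin{equation}\label{local}
v\in\tilde\tau^{-3\epsilon}\Lambda_y[[\tilde\tau]].
\end{equation}

For every integer $l$, we have
\[
\tilde\tau^l\in\tau^{l-\mu\epsilon}\Lambda_y[[\tau]],
\qquad
\tau^l\in\tilde\tau^{l-\mu\epsilon}\Lambda_y[[\tilde\tau]].
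\]
By the first relation, $V\otimes\Lambda$ is contained in $H^0(\overline T_b,(3+\mu)\Delta_b)\otimes\Lambda$. This space has polynomial dimension, and it is computed by Theorem \ref{curves}(1). By the second, \eqref{local} is a linear system of polynomial size in the coefficients of $\tau^l$ with $l<\mu\epsilon$.

We solve these systems over $k'$ and obtain $V\otimes\Lambda$. Finally, we expand along $\xi$ and impose $c_{i'}(v_i)=\delta_{ii'}$.
\end{proof}

\subsubsection{Recognition of rational functions}

\begin{lm}\label{pade}
Let $g\in F$ be regular at $b$, with partial degrees at most $\beta$. Set $\beta':=j\beta+2d$. Then $g$ has size at most $\beta'$, and it can be computed by linear algebra from $g\bmod\mathfrak m^{2\beta'd+1}$.
\end{lm}
\begin{proof}
We may assume that $g\ne0$. Write $g=P_1/Q_1$ with $P_1,Q_1\in K[x_1,\ldots,x_{j-1}]$ coprime. They have degree at most $\beta$ in each variable. Let $Z$ be the smallest divisor on the smooth projective model $\widetilde C$ of $C$ such that all their coefficients lie in $H^0(\widetilde C,Z)$.

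View $P_1$ and $Q_1$ as sections of $\cO(Z)$ on $\widetilde C$ over $k(x_1,\ldots,x_{j-1})$. They have no common zero at a point of $\widetilde C$, by the minimality of $Z$, and none elsewhere, by coprimality. Hence $\deg Z$ is the partial degree of $g$ along $C$, and $\deg Z\le\beta$.

Let $H$ be the divisor cut on $\widetilde C$ by the line at infinity. By Riemann--Roch, there is a nonzero $\psi\in H^0(\widetilde C,(\beta+d)H-Z)$. The homogenization of $h_u$ lies in the conductor of the homogeneous coordinate ring of $C$. Therefore the elements of $h_u\cdot H^0(\widetilde C,(\beta+d)H)$ are polynomials in $t,u$ of degree at most $\beta+2d$. Multiplying $P_1$ and $Q_1$ by $h_u\psi$, we obtain $g=P_0/Q_0$, with $P_0,Q_0$ of total degree at most $\beta'$.

Now solve the linear system
\[
Q'g\equiv P'\pmod{\mathfrak m^{2\beta'd+1}},
\]
where $P',Q'$ are polynomials over $k$ of degree at most $\beta'$, taken modulo $h$, and not both zero. The pair $(P_0,Q_0)$ is a solution. By B\'ezout's theorem, a polynomial of degree at most $2\beta'$ that is nonzero on $C\times\A^{j-1}$ vanishes at the smooth point $b$ to order at most $2\beta'd$. Thus every solution satisfies $Q'\ne0$ and $Q'P_0=P'Q_0$, that is, $g=P'/Q'$.
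\end{proof}

\subsection{The main results}\label{results}

\subsubsection{Direct images}

\begin{tm}\label{push}
{\rm({\bf Direct images in quantum polynomial time})}
Keep the conventions of \S\ref{towers}. From a presentation of a sheaf $\cL$ of rank $r$ on $B_j$, $j\ge1$, one can compute in quantum polynomial time presentations of $R^1\pi_!\cL$ and $R^2\pi_!\cL$, where $\pi:B_j\to B_{j-1}$ is the projection. These sheaves have rank at most $r\deg_{x_j}D_j$.
\end{tm}
\begin{proof}
The sheaves are lisse by Theorem \ref{tame}(1), so we only need their generic stalks. We use the notation of \S\ref{prep}.

Compute $T_b$ by Lemma \ref{fibre}. Since $3\Delta_b$ is very ample and $p$ is large, we can find a combination $v=\sum\lambda_iv_i$, with $\lambda_i\in\F_p$, that takes distinct values at the $\gamma$ geometric points of $T_b$ above $x=0$. Set $f:=D^3v$.

The function $f$ generates the function field of $T_F$ over $F(x)$, and its poles are bounded by those of $x^{3s}$. Its minimal polynomial $\Phi\in F[x,z]$ is therefore monic of degree $\gamma$ in $z$, and has degree at most $3s\gamma$ in $x$. Moreover, $\Phi(0,z)$ is separable.

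For any polynomial $\Psi\in F[x,z]$ with these degree bounds, the function $\Psi(x,f)$ has at most $J:=6s\gamma^2$ poles. Hence $\Phi$ is the only such polynomial that is monic of degree $\gamma$ in $z$ and satisfies
\[
\Phi(x,f)\equiv0\pmod{x^{J+1}}\qquad\text{along }\xi .
\]
Propositions \ref{degree} and \ref{taylor} and Lemma \ref{pade} give the coefficients $c_\nu(v)\in F$, $\nu\le J$, exactly. We then find $\Phi$ by linear algebra over $F$.

Let $F'$ be the splitting field over $F$ of $\Phi(0,z)\,P(0,z)\,(z^\ell-1)$. By Lemma \ref{group}(2), its degree is at most $\gamma^s|G|\ell$. Set $E':=F'(x,f)$.

All the points of $T_{F'}$ above $x=0$ are rational. Hence the deck transformations are defined over $F'$, and $\Gal(E'/F'(x))=\Gamma$. In particular, $E'$ is Galois over $F(x)$. The roots of $P$ lie in $F'[[x]]$ by Hensel's lemma. They also lie in $\overline F(x,f)$, because $N'\subseteq N$. Taking invariants under $\Gal(\overline F/F')$, we see that they lie in $E'$.

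By Proposition \ref{galois}, we compute the exact sequence
\[
1\longrightarrow\Gamma\longrightarrow\Gal(E'/F(x))\longrightarrow\Gal(F'/F)\longrightarrow1,
\]
together with an embedding $E\subseteq E'$. The embedding gives the action of the middle group on $L$. All these groups have polynomial order. The representations $H^i(\Gamma,L)$, $i=0,1$, of $\Gal(F'/F)$ are thus found by linear algebra over $\F_\ell$.

By Lemma \ref{group}(3) and Poincar\'e duality on $U_{\overline F}$, the generic stalk of $R^{2-i}\pi_!\cL$ is
\[
H^i(\Gamma,L)^\vee\otimes\mu_\ell^{\otimes-1}.
\]
Replacing $F'$ by the fixed field of the kernel of this representation gives the required presentation. The bound on the rank is in Lemma \ref{group}(3).
\end{proof}

\subsubsection{Zeta functions}

\begin{tm}\label{main}
{\rm({\bf Zeta functions in quantum polynomial time})}
Fix $n$, $m$ and $e$. There is a quantum algorithm with the following properties. Its input is a finite field $k=\F_q$, a nonzero $h\in k[t,u]$ of degree at most $d$, and polynomials $f_1,\ldots,f_m\in k[t,u,x_1,\ldots,x_n]$ of degree at most $d$ in $(t,u)$ and at most $e$ in $x$. With probability at least $2/3$, its output is the zeta function of the scheme $X$ in \eqref{X}. It runs in time polynomial in $d$ and $\log q$.
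\end{tm}
\begin{proof}
By Theorem \ref{small}(2), we need only polynomially many point counts, over extensions of $k$ of polynomial degree. It is therefore enough to compute $\#X(k)$.

This number lies between $0$ and $q^{n+2}$. By Chebyshev's estimate, it is determined by its residues modulo the primes $\ell\le\ell_0$, with $\ell_0=O(\log q)$. Let $c$ be a sufficiently large constant, depending only on $n,m,e$. If
\[
p\le\max\{N_0,(d\ell_0\log_2q)^c\},
\]
then Theorem \ref{small}(1) applies in polynomial time. Assume from now on that $p$ exceeds this bound, and fix $\ell\le\ell_0$.

{\em Step 1: reduction to cells.}
Replace $h$ by its squarefree part. After a linear change of $(t,u)$, we may assume that $h$ is monic in $u$, with degree in $u$ equal to its total degree. Since $p>d$, the equations $h=h_u=0$ have at most $d^2$ solutions. Among them are all the rational points that lie on two components, or on a component that is not geometrically irreducible.

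Let $C'$ be a geometrically irreducible component. The coefficients of the $f_i$ define a map $C'\to M$, which sends the generic point into one stratum $M_\alpha$ of Lemma \ref{cells}. Let $B_0\subseteq C'$ be the open set where $h_u\ne0$ and the map takes values in $M_\alpha$. The strata are defined by fixed polynomials. Hence $C'\setminus B_0$ has $O(d^2)$ points, and we can list its rational points.

By pull-back, $X|_{B_0}$ is partitioned into boundedly many cells over $B_0$, with equations of size $O(d)$ and of bounded degree in the other variables.

There remain the fibres $X_y$ over polynomially many rational points $y$ of $C$. For each of them, we apply the same decomposition to the constant family $X_y\times\A^1\to\A^1$, for which $B_0$ is the whole line. This family has $q\cdot\#X_y(k)$ rational points, and $q$ is invertible modulo $\ell$. Thus it is enough to count modulo $\ell$ the points of a cell $W\to B_j$.

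{\em Step 2: descent along the tower.}
Let $\cL$ be the direct image on $B_j$ of the constant sheaf $\F_\ell$ on $W$. Then $\#W(k)\equiv S(\cL)\pmod\ell$. A presentation of $\cL$ is given by the splitting field of the polynomial that defines $W$, with its permutation representation on the roots.

Apply Theorem \ref{push} and the trace formula \eqref{trace} $j$ times. We obtain
\[
S(\cL)=\sum_{i=1}^{2^j}\pm S(\cL_i),
\]
with known signs and with presented sheaves $\cL_i$ on $B_0$. At each step the ranks are multiplied by at most a constant, and the sizes grow at most polynomially. There are at most $n$ steps. Hence the ranks stay bounded independently of $d$, $q$ and $\ell$, and the sizes stay polynomial. For a suitable $c$, the characteristic is large at every step.

{\em Step 3: the base curve.}
Proposition \ref{cheb} computes each $S(\cL_i)$. This gives $\#X(k)$ modulo every $\ell\le\ell_0$, and we conclude by the Chinese remainder theorem.
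\end{proof}

\begin{rmk}
Quantum computation enters only through Theorem \ref{curves}(2). The proof is thus a classical randomized polynomial-time reduction to point counts and class group computations on curves. The exponent depends on $n,m,e$, and we have made no attempt to optimize it.
\end{rmk}

\begin{rmk}\label{limit}
The bound on $e$ is essential to the method. A pencil of plane sections of a general surface of degree $d$ in $\PP^3$ gives a sheaf of rank about $d^2$. In general, the cover that trivializes this sheaf has degree exponential in $d$. We do not know how to compute the zeta function of such a surface in quantum time polynomial in $d$ and $\log q$.
\end{rmk}

\section{Applications}\label{appl}

\subsection{$L$-functions of elliptic curves}

\begin{cor}\label{ell}
Let $K$ be the function field of a geometrically irreducible plane curve $\{h=0\}$ of degree at most $d$ over $\F_q$. Let $E/K$ be an elliptic curve, given by a Weierstrass equation whose coefficients are polynomials in $t,u$ of degree at most $d$. Then $L(E/K,T)$, and in particular the analytic rank of $E$, can be computed in quantum time polynomial in $d$ and $\log q$.
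\end{cor}
\begin{proof}
After exchanging $t$ and $u$ if necessary, $h_u\ne0$ in $K$. Let $\delta$ be the discriminant of the equation, and let $B$ be the curve $\{h=0,\ \delta h_u\ne0\}$. Let $W\to B$ be the family of affine Weierstrass curves. After adding a variable $z$ and the equation $z\delta h_u=1$, both $B$ and $W$ have the form \eqref{X}, with $e=3$ and with $d$ replaced by $O(d)$. Comparing Euler factors gives
\[
\prod_{v\in B}L_v(E/K,T)=\frac{Z(B,qT)}{Z(W,T)}.
\]
Theorem \ref{main} computes the right-hand side. The other places are polynomial in number and in degree, and the valuations of $\delta$ and of the coefficients there are polynomially bounded. Their Euler factors are given by Tate's algorithm \cite{Ta} and, in the case of good reduction, by Theorem \ref{curves}(2).
\end{proof}

The analytic rank is an upper bound for the rank of $E(K)$, with equality if and only if the Tate--Shafarevich group is finite \cite{Ta2,Mi}. Whenever that group is finite, Corollary \ref{ell} therefore computes the Mordell--Weil rank.

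\subsection{Frobenius on the middle cohomology}

\begin{cor}\label{middle}
Fix $n\ge1$ and $e\ge1$. Let $X\subseteq\PP^1\times\PP^n$ be a smooth hypersurface over $\F_q$ of bidegree $(d,e)$, with $d\ge1$. The characteristic polynomial of Frobenius on $H^n(X_{\bar k},\mathbb Q_\ell)$ can be computed in quantum time polynomial in $d$ and $\log q$.
\end{cor}
\begin{proof}
The standard partition of $\PP^1\times\PP^n$ into affine spaces cuts $X$ into $2n+2$ pieces, each of which is covered by Theorem \ref{main}. This gives $Z(X,T)$. By the Lefschetz hyperplane theorem and Poincar\'e duality, the factors of $Z(X,T)$ in degrees other than $n$ are determined by the cohomology of $\PP^1\times\PP^n$.
\end{proof}

For $n=2$ and $e=3$, these are surfaces fibred in curves of genus one. For $n=2$, $e\ge4$ and $d\ge3$, they are surfaces of general type. For $n=3$ and $e=4$, they are threefolds fibred in K3 surfaces. In each case the degree of the characteristic polynomial grows linearly with $d$.

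\end{document}
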